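\documentclass[11pt,a4paper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\OrderT}{\tilde{\mathrm{O}}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\hel}{\mathrm{hel}^2}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\La}{\mathcal{L}}

\title{Tight Space Bounds for Estimating Matching and Vertex Cover Size in Dynamic Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
Dark and Konrad [CCC 2020] proved that finding an $\alpha$-approximate \textsf{Maximum Matching} or \textsf{Minimum Vertex Cover} in an insertion-deletion stream takes $\Omega(n^2/\alpha^3)$ and $\Omega(n^2/\alpha^2)$ bits, respectively. We show that these problems remain hard when only the \emph{size} of an optimal solution is asked for. For every $1\le\alpha\le\sqrt n$, the one-pass space complexity of estimating either size within a factor $\alpha$, on streams of polynomial length, is
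\[
\tilde\Theta\left(\frac{n^2}{\alpha^5}+\frac{n^{3/2}}{\alpha^3}\right) .
\]
The best previous bounds were $\Omega(n/\alpha^2)$ and $\OrderT(n^2/\alpha^4)$, due to Assadi, Khanna and Li [SODA 2017], and we improve both. For $\alpha\le n^{1/6}/\log^2 n$, we also prove the lower bound in the restricted setting of Dark and Konrad: two parties, one message, simple graphs, and $\Order(n^2)$ updates.
\end{abstract}

\section{Introduction}

An \emph{insertion-deletion}, or \emph{dynamic}, graph stream describes a graph on $n$ vertices by a sequence of edge insertions and deletions \cite{agm12}. The space needed to \emph{find} a large matching or a small vertex cover in one pass over such a stream is known. Following work of Konrad \cite{k15}, Assadi et al.\ \cite{akly16} and Chitnis et al.\ \cite{ccehmmv16}, Dark and Konrad \cite{dk20} proved lower bounds of $\Omega(n^2/\alpha^3)$ bits for an $\alpha$-approximate \textsf{Maximum Matching} and $\Omega(n^2/\alpha^2)$ bits for an $\alpha$-approximate \textsf{Minimum Vertex Cover}. Their bounds hold for short streams that describe simple graphs. Algorithms of Assadi and Shah \cite{as22} and of Naidu and Shah \cite{ns22} match them up to constant factors.

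The reductions in \cite{dk20} read hidden bits off the reported solution, so they do not apply to an algorithm that reports only a number. For estimating the size of a maximum matching within a factor $\alpha$, Assadi, Khanna and Li \cite{akl17} gave an algorithm with space $\OrderT(n^2/\alpha^4)$ and a lower bound of $\Omega(n/\alpha^2)$. They also showed that a factor of $1+\epsilon$ requires space $n^{2-\Order(\epsilon)}$. To our knowledge, it has remained open whether some constant factor can be achieved in space $\OrderT(n)$.

\vspace{0.1cm}
\textbf{Our Results.}
Let $\mu(G)$ and $\tau(G)$ be the sizes of a maximum matching and of a minimum vertex cover of $G$. We prove three bounds for estimating $\mu$ or $\tau$ within a factor $\alpha$, where $1\le\alpha\le\sqrt n$.
\begin{enumerate}
\item Every one-pass algorithm for streams of polynomial length needs $\Omega\big(n^2/(\alpha^5\log^3 n)+n^{3/2}/\alpha^3\big)$ bits (Theorem~\ref{thm:multi}).
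\item If $\alpha\le n^{1/6}/\log^2 n$, then $\Omega(n^2/(\alpha^5\log^8 n))$ bits are needed already in the two-party model of \cite{dk20}, on simple bipartite graphs (Theorem~\ref{thm:simple}).
\item A linear sketch of $\OrderT(n^2/\alpha^5+n^{3/2}/\alpha^3)$ bits suffices (Theorem~\ref{thm:alg}).
\end{enumerate}
This determines the space complexity up to poly-logarithmic factors. The dominant term changes at $\alpha=n^{1/4}$, and from $\alpha=\sqrt n$ on, poly-logarithmic space is enough. For poly-logarithmic $\alpha$, the second result shows that both lower bounds of Dark and Konrad hold, in their model and up to poly-logarithmic factors, for algorithms that output no solution at all. For $\alpha>n^{1/6}/\log^2n$ our lower bound uses parallel edges, and we do not know whether they can be avoided.

\vspace{0.1cm}
\textbf{The Models.}
An \emph{$\alpha$-estimate} of $\mu$ is a number in $[\mu/\alpha,\mu]$, and an $\alpha$-estimate of $\tau$ is a number in $[\tau,\alpha\tau]$. We have $\mu\le\tau\le2\mu$ in general, and $\mu=\tau$ in bipartite graphs. All our hard instances are bipartite, so it is enough to discuss $\mu$. Algorithms and protocols may err with probability $1/10$.

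Streams have length polynomial in $n$, and edge multiplicities never become negative. Space is the number of bits kept between updates. In both the upper and the lower bounds, read-only random bits are free. In the \emph{one-way two-party model with deletions} \cite{dk20}, Alice has a simple graph with edge set $E$ and Bob has a set $E'\subseteq E$. After one message from Alice, Bob must answer for the graph $E\setminus E'$. A lower bound in this model applies to streams of length $\Order(n^2)$ that never contain parallel edges.

\vspace{0.1cm}
\textbf{Our Techniques.}
As in \cite{dk20}, we insert a dense random bipartite graph and later delete almost all of it inside a random submatrix $R\times C$ that misses a $\Theta(1/\alpha)$ fraction of the rows and columns. The edges outside $R\times C$ add little to the matching size, but they mask the sparse graph $Z$ that is left inside. We show that an algorithm with $s$ bits of memory then learns no more about $Z$ than it would from $\Order(s\alpha^2)$ non-adaptive queries to the adjacency matrix of $Z$. For this, we let the mask be a sum of $\Order(\log n)$ independent matrices. The idea of summing the inputs of many players is taken from the simulation of streaming algorithms by linear sketches of Hosseini et al.\ \cite{hly19}.

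We then give two pairs of distributions for $Z$, each with a large gap in matching size. Telling them apart takes $\tilde\Omega(n^2/\alpha^3)$ and $\Omega(n^{3/2}/\alpha)$ queries, respectively. In the first pair, each row has a parameter that says how strongly it prefers a small hidden set of columns, and the two laws of this parameter share their first $\Theta(\log n)$ moments. We obtain these laws by adapting \v{S}palek's dual polynomial for OR \cite{s08}. In the second pair, edges join vertices of different hidden types in one case and of equal types in the other.

In a simple graph, masks cannot be summed, and Alice's message may carry a little information about every entry. Here we show that, with high probability, Bob learns little about the hidden set of columns. A hypercontractive inequality then shows that he cannot detect the higher moments of a row's parameter. Hypercontractivity plays a similar role in the lower bound for Boolean Hidden Matching \cite{gkkrw07}.

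The algorithm of \cite{akl17} samples vertices at a rate of about $1/\alpha$. Ours samples one side at rate $1/\alpha$ and the other at rate $1/\alpha^2$. Greedy matchings on these samples define a vertex set that covers nearly all edges if $\mu$ is small, and a third sample, at rate $1/\sqrt n$, tests whether it does. That greedy matchings on vertex samples reduce degrees is known from parallel algorithms, e.g.\ \cite{bhh19}. We access the samples by hashing vertices into buckets, as in \cite{ccehmmv16}, with Count-Min counters \cite{cm05}.

\vspace{0.1cm}
\textbf{Further Related Work.}
The dynamic lower bounds of \cite{k15,akly16,akl17} rely on the equivalence of streaming algorithms and linear sketches \cite{lnw14,ahlw16}, which needs very long streams. See \cite{kp20} for the limits of this equivalence and \cite{jly26} for streams of polynomial length. Kapralov et al.\ \cite{kmnt20} used graphs with equal local statistics and very different matching sizes to prove lower bounds for estimation from random edge samples. Shah \cite{s26} proved lower bounds for estimation from non-adaptive adjacency \emph{list} queries. For graphs of bounded arboricity, McGregor \cite{m26} obtains a constant-factor estimate in dynamic streams with space $\OrderT(n^{2/3})$.

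\vspace{0.1cm}
\textbf{Outline.}
Section~\ref{sec:entropy} contains the entropy inequality behind both reductions, and Section~\ref{sec:dist} the hard distributions. We prove the lower bound for multi-graphs in Section~\ref{sec:multi} and the one for simple graphs in Section~\ref{sec:simple}. The algorithm is in Section~\ref{sec:alg}.

\section{Augmented Bi-Index in Entropy Form}\label{sec:entropy}

We identify a matrix with the bipartite graph of its non-zero entries, and write $v$ for rows and $u$ for columns. The restriction of a matrix $X$ to a set $F$ of positions is $X_F$. Entropy $H$ and mutual information $I$ are measured in nats, and $n$ is assumed to be large.

Let $X$ be a random $N\times N$ matrix, with any distribution, over an alphabet of size $W$. Its \emph{deficiency} is $\Delta(X)=N^2\ln W-H(X)$. For $R,C\subseteq[N]$ and $e\in R\times C$, let
\[
\kappa_e(R,C)=\ln W-H\big(X_e \mid X_{(R\times C)\setminus\{e\}}\big)\ \ge 0 .
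\]
This measures how well the entry $e$ can be predicted from the rest of the submatrix. The next lemma is an entropy version of the lower bound for \textsf{Augmented Bi-Index} in \cite{dk20}, and it uses the same lexicographic order.

\begin{lemma}\label{lem:bind}
If $R$ and $C$ omit each index independently with probability $\sigma$, then
\[
\Exp_{R,C}\sum_{e\in R\times C}\kappa_e(R,C)\le\Delta(X)/\sigma^2 .
\]
\end{lemma}
\begin{proof}
Give the rows and columns independent uniform labels $a_v,b_u\in[0,1]$, and take $R=\{v:a_v\le1-\sigma\}$ and $C=\{u:b_u\le1-\sigma\}$. Order the positions $(v,u)$ lexicographically by $(a_v,b_u)$. By the chain rule, $\Delta(X)=\sum_e(\ln W-H(X_e\mid X_{<e}))$, and all terms are non-negative.

Let $e=(v,u)$. If $a_v,b_u>1-\sigma$, then all other positions of $(R\cup\{v\})\times(C\cup\{u\})$ precede $e$, so the term of $e$ is at least $\kappa_e(R\cup\{v\},C\cup\{u\})$. This event has probability $\sigma^2$ and is independent of the pair $(R\cup\{v\},C\cup\{u\})$. Hence
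\[
\Delta(X)\ge\sigma^2\,\Exp\sum_{e=(v,u)}\kappa_e(R\cup\{v\},C\cup\{u\}) .
\]
Now keep only the terms with $e\in R\times C$. \qed
\end{proof}

\section{Hard Distributions}\label{sec:dist}

In Sections~\ref{sec:dist} to~\ref{sec:simple} we use the parameters
\[
N=\lfloor n/2\rfloor,\quad \rho=\frac1{1000\alpha},\quad t=\lceil3\log_2N\rceil,\quad m=\frac{t^2}{\rho},\quad p=\frac mN,\quad D=\frac p\rho .
\]
We define two pairs $(\Sm_i,\La_i)$ of distributions of a matrix $Z\in\{0,1\}^{N\times N}$. The matching size will be small under $\Sm_i$ and large under $\La_i$.

\subsection{Construction}

\begin{lemma}\label{lem:moments}
There are finitely supported distributions $\nu_\Sm$ on $[0,1]$ and $\nu_\La$ on $[0,1-1/m]$ such that $\nu_\Sm(\{1\})\ge1-4\rho$ and every polynomial $g$ satisfies
\[
|\Exp_{\nu_\Sm}g-\Exp_{\nu_\La}g|\le N^{-3}\max\{|g(\lambda)| : \lambda\in\mathbb C,\ |\lambda|\le2\} .
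\]
\end{lemma}
\begin{proof}
Consider the $t+2$ nodes $0$, $1$, and $j^2/\rho$ for $j\in[t]$. Give node $w$ a weight $c(w)$ proportional to $1/\prod_{w'\ne w}(w-w')$, scaled so that $c(0)=1$. By Lagrange interpolation, $\sum_wc(w)w^d=0$ for $0\le d\le t$. Expanding the products gives
\[
|c(j^2/\rho)|=\frac1{j^2/\rho-1}\cdot\frac{2(t!)^2}{(t-j)!\,(t+j)!}\le\frac{2\rho}{j^2-\rho} ,
\]
and these numbers sum to at most $4\rho$. Moreover, $c(1)<0$. So the positive and the negative part of $c$ have the same mass, which lies in $[1,1+4\rho]$. Normalize the two parts, and let $\nu_\Sm$ and $\nu_\La$ be their respective images under $w\mapsto1-w/m$. The claims on the supports and on $\nu_\Sm(\{1\})$ follow.

The two distributions have the same moments up to order $t$, and their higher moments differ by at most $1$. If $|g|\le K$ on the disc of radius $2$, then by Cauchy's estimate the coefficient of $\lambda^d$ in $g$ has modulus at most $K2^{-d}$. The expectations thus differ by at most $K2^{-t}\le KN^{-3}$. \qed
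\end{proof}

In both pairs, all rows and columns first receive independent \emph{types}. Given the types, the entries of $Z$ are independent.

\vspace{0.1cm}
\textbf{The First Pair} (defined for $\alpha\le n^{1/4}$, so that $D=o(1)$). Column $u$ has type $h_u\sim\Ber(\rho)$. Row $v$ has type $\lambda_v$, drawn from $\nu_\Sm$ under $\Sm_1$ and from $\nu_\La$ under $\La_1$. We set
\[
\Pr[Z_{vu}=1]=p\,\big(1+\lambda_v\chi(h_u)\big)\in[0,D],\qquad\text{where }\chi(h)=h/\rho-1 .
\]

\textbf{The Second Pair} (defined for $\rho^2N\ge1$). Rows and columns have types $x_v,y_u\sim\Ber(\rho)$. Let $\phi_1(x)=x/\rho$ and $\phi_0(x)=(1-x)/(1-\rho)$, which both have mean $1$. We set
\[
N\cdot\Pr[Z_{vu}=1]=\begin{cases}\phi_0(x_v)\phi_1(y_u)+\phi_1(x_v)\phi_0(y_u)&\text{under }\Sm_2,\\ \phi_0(x_v)\phi_0(y_u)+\phi_1(x_v)\phi_1(y_u)&\text{under }\La_2 .\end{cases}
\]

\subsection{Analysis}

\begin{lemma}\label{lem:gap}
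Let $i\in\{1,2\}$. Let $R,C\subseteq[N]$ be independent of $Z$ and omit each index independently with probability at most $\rho$. The following hold with probability $1-o(1)$.
\begin{enumerate}
\item Under $\Sm_i$, every $N\times N$ bipartite graph whose edges inside $R\times C$ belong to $Z$ has $\mu\le N/(100\alpha)$.
\item Under $\La_i$, we have $\mu(Z_{R\times C})\ge N/10$, even if each edge is first dropped independently with probability $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under $\Sm_1$, the columns of type $1$ and the rows with $\lambda_v\ne1$ cover $Z$. Under $\Sm_2$, the vertices of type $1$ do. Add the rows outside $R$ and the columns outside $C$. The resulting cover has expected size at most $7\rho N$. As $\rho N\to\infty$, a Chernoff bound shows that its size is at most $10\rho N=N/(100\alpha)$ with probability $1-o(1)$.

Under $\La_1$ all entries have probability at least $p/m=1/N$, and under $\La_2$ this is true of all entries between vertices of type $0$. So, with probability $1-o(1)$ over the types, $R$ and $C$, the remaining graph can be coupled to contain a random bipartite graph with $\lceil0.9N\rceil$ vertices per side and edge probability $1/(2N)$. Its number of isolated edges has mean at least $0.81N/(2\mathrm e)>0.14N$. One entry changes this number by at most $2$, so the variance is $\Order(N)$ by the Efron--Stein inequality. Chebyshev's inequality completes the proof. \qed
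\end{proof}

Next we show that few non-adaptive queries cannot separate the two distributions of a pair.

\begin{lemma}\label{lem:query}
For a fixed set $F\subseteq[N]^2$, let $\mathrm{tv}_i(F)$ be the total variation distance between the laws of $Z_F$ under $\Sm_i$ and $\La_i$. Then
\[
\mathrm{tv}_1(F)\le N^{-2}\exp(8pD|F|)\qquad\text{and}\qquad \mathrm{tv}_2(F)\le\frac{16|F|^2}{\rho^2N^3} .
\]
\end{lemma}
\begin{proof}
Let $d_v$ and $d_u$ be the numbers of positions of $F$ in row $v$ and in column $u$. Let $\partial$ be the signed measure on $\{0,1\}$ with $\partial(1)=1$ and $\partial(0)=-1$.

\emph{First pair.} We switch the rows from $\nu_\Sm$ to $\nu_\La$ one at a time. Consider the step for row $v$, and condition on the types of all other rows. Fix an event determined by $Z_F$, and let $g(\lambda)$ be its probability when $\lambda_v=\lambda$. Let $P_u^h$ be the law, given $h_u=h$, of the entries of $F$ that lie in column $u$ but not in row $v$. The joint law of these entries and $Z_{vu}$ is
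\[
\Exp_h\big[P^h_u\otimes(\Ber(p)+\lambda p\chi(h)\partial)\big]=\Exp_h[P_u^h]\otimes\Ber(p)+\lambda p(1-\rho)(P_u^1-P_u^0)\otimes\partial .
\]
We have $\|P_u^1-P_u^0\|_1\le2Dd_u$. So for complex $|\lambda|\le2$, this measure has $\ell_1$-norm at most $1+8pDd_u$. The columns are independent, so $g$ is a polynomial with $|g(\lambda)|\le\exp(8pD|F|)$ on this disc. Apply Lemma~\ref{lem:moments} and sum over the $N$ steps.

\emph{Second pair.} We switch the entries of $F$ from one formula to the other, one at a time. Switching $(v,u)$ changes its probability by $\phi(x_v)\phi(y_u)/N$, where $\phi=\phi_1-\phi_0$. Condition on all types except $x_v$ and $y_u$. Let $P^x$ be the law of the other entries of $F$ in row $v$ given $x_v=x$, and define $\bar P^y$ in the same way for column $u$. Since $\Exp_x[\phi(x)P^x]=P^1-P^0$, the law of $Z_F$ changes by
\[
\tfrac1N\,(P^1-P^0)\otimes(\bar P^1-\bar P^0)\otimes\partial\otimes(\text{law of the remaining entries}) .
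\]
In total variation this is $\|P^1-P^0\|_1\|\bar P^1-\bar P^0\|_1/N$.

The first norm depends only on column types. Under either formula, an entry in a row of type $x$ has average probability $(\phi_0(x)+\phi_1(x))/N\le1/(\rho N)$, so this norm has mean at most $4d_v/(\rho N)$. Likewise, the second norm depends only on row types and has mean at most $4d_u/(\rho N)$. The step therefore costs at most $16d_vd_u/(\rho^2N^3)$. Finally, $\sum_{(v,u)\in F}d_vd_u\le|F|^2$. \qed
\end{proof}

In the next two sections, we say that an algorithm or protocol \emph{accepts} if its estimate is at least $N/(10\alpha)$. Its \emph{advantage} is the probability of accepting under $\La_i$ minus that under $\Sm_i$.

\section{Multi-graphs}\label{sec:multi}

Let $\mathbf A$ be a streaming algorithm that computes an $\alpha$-estimate of $\mu$ with $s$ bits of space.

\subsection{Reduction}

Let $W=N^3$ and $\ell=2t$. Draw $Z$ from $\Sm_i$ or $\La_i$. Independently, draw uniform matrices $X^1,\dots,X^\ell\in[W]^{N\times N}$, and sets $R,C$ that omit each index independently with probability $\rho$. Let $Y=\sum_jX^j$.

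The stream begins with $\ell$ phases. Phase $j$ inserts $X^j_e$ copies of every edge $e$. Afterwards, $Y_e-Z_e$ copies of every edge $e\in R\times C$ are deleted. Edges are always treated in a fixed order. The stream has length $\Order(n^5\log n)$, no multiplicity becomes negative, and the final graph equals $Z$ inside $R\times C$. By Lemma~\ref{lem:gap}, $\mathbf A$ has advantage at least $0.8-o(1)$. We fix its random bits so that this remains true.

\subsection{Analysis}

\begin{lemma}\label{lem:toquery}
The advantage of $\mathbf A$ is at most $0.1+o(1)+\max\{\mathrm{tv}_i(F):|F|\le160s/\rho^2\}$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the list of memory states at the ends of the $\ell$ phases. The tuples $(X^1,\dots,X^\ell)$ that produce a given list $\pi$ form a product set. Given $\Pi=\pi$, the matrices $X^j$ are therefore independent, and their deficiencies sum to $\ln(1/\Pr[\Pi=\pi])$. The mean of this sum is $H(\Pi)\le\ell s$.

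Given $(\Pi,R,C)$, let $\kappa^j_e$ be the quantity $\kappa_e(R,C)$ for the conditional law of $X^j$. Let $F$ be the set of all $e\in R\times C$ such that $\kappa_e^j>1/8$ for more than $\ell/2$ indices $j$. By Lemma~\ref{lem:bind},
\[
\Exp|F|\le\frac{16}\ell\,\Exp\sum_j\sum_{e\in R\times C}\kappa^j_e\le\frac{16s}{\rho^2} .
\]
So $|F|\le160s/\rho^2$ with probability at least $0.9$.

Fix $(\Pi,R,C)$ and let $f_j$ be the conditional law of $X^j_{R\times C}$. The conditional law of $Y_{R\times C}$ is the convolution $f=f_1*\dots*f_\ell$. Fix $e\in(R\times C)\setminus F$. For a measure $g$ on $\mathbb Z^{R\times C}$, let $\nabla(g)$ be the $\ell_1$-distance between $g$ and its translate by $1$ in coordinate $e$. Then $\nabla(g'*g)\le\|g'\|_1\nabla(g)$ for all signed measures $g'$.

Let $\bar f_j$ be obtained from $f_j$ by resampling coordinate $e$ uniformly from $[W]$. Then $\nabla(\bar f_j)=2/W$, and the relative entropy of $f_j$ with respect to $\bar f_j$ is $\kappa^j_e$. If $\kappa_e^j\le1/8$, then Pinsker's inequality gives $\|f_j-\bar f_j\|_1\le1/2$. In this case, every probability measure $g$ satisfies
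\[
\nabla(f_j*g)\le\nabla(\bar f_j*g)+\nabla((f_j-\bar f_j)*g)\le\frac2W+\frac12\nabla(g) .
\]
At least $t$ indices $j$ are of this kind, and convolving with the other $f_j$ does not increase $\nabla$. Hence $\nabla(f)\le4/W+2\cdot2^{-t}\le6/N^3$.

It follows that, for every fixed $Z$, replacing all entries of $Z$ outside $F$ by $0$ changes the law of $(Y-Z)_{R\times C}$ by at most $3/N$ in total variation. The output of $\mathbf A$ is a function of $\Pi,R,C$ and $(Y-Z)_{R\times C}$, and $Z$ is independent of $(\Pi,R,C,Y)$. So the advantage given $(\Pi,R,C)$ is at most $\mathrm{tv}_i(F)+6/N$. Averaging proves the lemma. \qed
\end{proof}

\begin{theorem}\label{thm:multi}
Let $1\le\alpha\le\sqrt n$. Every one-pass algorithm that computes an $\alpha$-estimate of $\mu$ or $\tau$ for bipartite multi-graph streams of length $\Order(n^5\log n)$ uses space
\[
\Omega\left(\frac{n^2}{\alpha^5\log^3n}+\frac{n^{3/2}}{\alpha^3}\right) .
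\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:toquery}, whenever pair $i$ is defined, some $F$ with $|F|\le160s/\rho^2$ has $\mathrm{tv}_i(F)\ge1/2$.

For $i=2$, Lemma~\ref{lem:query} gives $|F|=\Omega(\rho N^{3/2})$, so $s=\Omega(n^{3/2}/\alpha^3)$. If the second pair is not defined, then $\alpha=\Omega(\sqrt n)$ and this bound is trivial.

For $i=1$, Lemma~\ref{lem:query} gives $|F|\ge\ln N/(8pD)=\Omega(\rho^3N^2/\log^3N)$, so $s=\Omega(n^2/(\alpha^5\log^3n))$. If the first pair is not defined, then $\alpha>n^{1/4}$ and this bound follows from the previous one. \qed
\end{proof}

\section{Simple Graphs}\label{sec:simple}

In this section $\alpha\le n^{1/6}/\log^2n$. Let $\mathcal P$ be a one-way two-party protocol that computes an $\alpha$-estimate of $\mu$ with a message of $s$ bits.

\subsection{Reduction}

Let $\sigma=\rho/(2t)$, and note that $D/\sigma=o(1)$. Draw $t$ independent triples $\omega_j=(R_j,C_j,Q_j)$ of subsets of $[N]$. The sets $R_j$ and $C_j$ omit each index with probability $\sigma$, the set $Q_j$ contains each index with probability $\sigma$, and all these choices are independent. Put
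\[
R=\bigcap_{j=1}^t(R_j\setminus Q_j)\qquad\text{and}\qquad C=\bigcap_{j=1}^tC_j .
\]
These sets omit each index independently with probability at most $\rho$.

Independently, draw a uniform matrix $A\in\{0,1\}^{N\times N}$, and draw $Z$ from $\Sm_1$ or $\La_1$. Alice holds the edges of $A$. Bob deletes the edges of $A\setminus Z$ that lie in $R\times C$. Inside $R\times C$ the remaining graph is $A\cap Z$, so $\mathcal P$ has advantage at least $0.8-o(1)$ by Lemma~\ref{lem:gap}. We fix its random bits so that this remains true. The message $M$ is then a function of $A$, and Bob's output is a function of his \emph{view}
\[
V=\big(M,\ R,\ C,\ (A\setminus Z)_{R\times C}\big) .
\]

\subsection{Analysis}

We first bound what the view reveals about the column types $h=(h_u)_u$. For this we allow a more general $Z$: until the end of Lemma~\ref{lem:whp}, its entries are independent given $h$, with $\Pr[Z_{vu}=1]=\pi_v(h_u)$ for arbitrary fixed numbers $\pi_v(0),\pi_v(1)\in[0,D]$.

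Write $\hel(P,P')=\sum_y(\sqrt{P(y)}-\sqrt{P'(y)})^2$. This is the square of a metric, and it is at most the $\ell_1$-distance, the relative entropy, and the $\chi^2$-divergence.

\begin{lemma}\label{lem:bit}
Let $U\sim\Ber(\epsilon)$ with $1/N\le\epsilon\le1/2$, and let $Y$ have law $P_b$ given $U=b$. Then $I(U;Y)\le9\epsilon\ln N\cdot\hel(P_1,P_0)$.
\end{lemma}
\begin{proof}
Consider an outcome with probability $x$ under $P_1$ and $y$ under $P_0$, and let $z=\epsilon x+(1-\epsilon)y$. Its contribution to $I(U;Y)$ is $\epsilon x\ln(x/z)+(1-\epsilon)y\ln(y/z)$. If $x>4y$, this is at most $\epsilon x\ln(1/\epsilon)\le4\epsilon\ln N\,(\sqrt x-\sqrt y)^2$. Otherwise, let $d(x,y)=x\ln(x/y)-x+y$, which lies in $[0,(x-y)^2/y]$. The contribution equals $\epsilon d(x,y)-d(z,y)$, which is at most $\epsilon(x-y)^2/y\le9\epsilon(\sqrt x-\sqrt y)^2$. \qed
\end{proof}

We will use the following observation twice. Let $X,U_1,\dots,U_k$ be independent, and suppose that each $U_i$, together with its own fresh randomness, selects entries of the matrix $X$ to be set to $0$. Let $X'$ be the result of all $k$ operations, and let $X^{(i)}$ be the result of the $i$-th alone. Then
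\begin{equation}\label{eq:subadd}
I(U_1,\dots,U_k;X')=\sum_iI(U_i;X',U_{<i})\le\sum_iI(U_i;X^{(i)}) ,
\end{equation}
because $(X',U_{<i})$ can be generated from $X^{(i)}$.

The rows in $Q_j$ are not part of the view, so we may change $Z$ there in the analysis. We use this freedom to make the two column types alike on average. For a set $Q$ of rows and $b\in\{0,1\}$, define
\[
\tilde\pi_v(b,Q)=\begin{cases}\pi_v(b)&\text{if }v\notin Q,\\ \big(D-(1-\sigma)\pi_v(b)\big)/\sigma&\text{if }v\in Q .\end{cases}
\]
This number lies in $[0,D/\sigma]$. If $\Pr[v\in Q]=\sigma$, then its mean is $D$ for both values of $b$.

\begin{lemma}\label{lem:column}
Fix $R',C'\subseteq[N]$ and $u\in C'$. Let $X\in\{0,1\}^{R'\times C'}$ have any distribution, and write $\kappa_e=\kappa_e(R',C')$. Independently, let $h_u\sim\Ber(\rho)$ and let $Q$ contain each row independently with probability $\sigma$. Obtain $X'$ by setting each entry $(v,u)$, $v\in R'$, to $0$ independently with probability $\tilde\pi_v(h_u,Q)$. Then
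\[
I(h_u;X'\mid Q)=\Order(\rho\log^2N)\cdot\sum_{v\in R'}\big(D\kappa_{(v,u)}+D^2/\sigma\big) .
\]
\end{lemma}
\begin{proof}
Let $f$ be the law of $X$, and let $f_{e,\eta}$ be its law after the single entry $e$ is set to $0$ with probability $\eta$. Let $a$ be the probability that $X_e=1$ given the other entries. If $a\le3/4$, the two conditional laws of this entry have $\chi^2$-divergence $\eta^2a/(1-a)\le3\eta^2$. In any case their $\ell_1$-distance is at most $2\eta$. By Pinsker's inequality, $\Pr[a>3/4]\le8\kappa_e$. Hence
\begin{equation}\label{eq:entry}
\hel(f_{e,\eta},f)\le16\eta\kappa_e+3\eta^2 .
\end{equation}

Let $P_{b,Q}$ be the law of $X'$ given $h_u=b$ and $Q$. The average $\bar P=\Exp_QP_{b,Q}$ arises from $X$ by setting each entry of column $u$ to $0$ independently with probability $D$. In particular, it does not depend on $b$. By Lemma~\ref{lem:bit} and the triangle inequality,
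\[
I(h_u;X'\mid Q)\le18\rho\ln N\sum_{b=0}^1\Exp_Q\,\hel(P_{b,Q},\bar P)\le18\rho\ln N\sum_{b=0}^1I(Q;X'\mid h_u=b) .
\]
Fix $b$ and apply \eqref{eq:subadd} to the indicators of the events $v\in Q$. By Lemma~\ref{lem:bit}, the term of row $v\in R'$ is at most $9\sigma\ln N\cdot\hel(f_{e,\eta},f_{e,\eta'})$, where $e=(v,u)$ and $\eta,\eta'\le D/\sigma$. By \eqref{eq:entry} and the triangle inequality, this is $\Order(\log N)(D\kappa_e+D^2/\sigma)$. \qed
\end{proof}

Our hybrid argument has $N$ steps, so a bound on the average information is not enough. We need a tail bound for the \emph{information density} $\imath(U;Y)=\ln(\Pr[U\mid Y]/\Pr[U])$, a random variable with mean $I(U;Y)$.

\begin{lemma}\label{lem:whp}
With probability at least $1-N^{-2}$ we have $\imath(h;V)\le r$, where
\[
r=\Order(\log^2N)\cdot\left(\frac{\rho D(s+\log N)}{\sigma^2}+\frac{\rho D^2N^2}{\sigma}+\sqrt N\right) .
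\]
\end{lemma}
\begin{proof}
Let $\delta=N^{-3}$ and $L=\lceil\sqrt N\rceil$. Split the columns into $L$ groups of size at most $L$, and let $h^g$ be the types in group $g$. For $j\in[t]$, obtain $Z^j$ from $Z$ by redrawing the entries in the rows of $Q_j$ with probabilities $\tilde\pi_v(h_u,Q_j)$. Let $V^{j,g}$ consist of $M$, $\omega_j$, and the matrix $A_{R_j\times C_j}$ with the edges of $Z^j$ in the columns of group $g$ removed. Put
\[
\xi_{j,g}=\max\{0,\imath(h^g;V^{j,g})\}\qquad\text{and}\qquad\xi_j=\sum_g\xi_{j,g} .
\]

\emph{Step 1: It suffices to bound one $\xi_j$.} We have $\imath(h;V)=\sum_g\imath(h^g;V,h^{<g})$. Since $R\subseteq R_j\setminus Q_j$ and $C\subseteq C_j$, the pair $(V,h^{<g})$ can be generated from $V^{j,g}$: draw the other triples, and draw the types and the entries of $Z$ in the other groups. For any Markov chain $U\to Y\to Y'$,
\[
\Exp\exp\big(\imath(U;Y')-\imath(U;Y)\big)=\Exp\,\frac{\Pr[U\mid Y']}{\Pr[U\mid Y]}\le1 .
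\]
By Markov's inequality, with probability at least $1-tL\delta$ we thus have $\imath(h;V)\le\xi_j+L\ln(1/\delta)$ for all $j$.

\emph{Step 2: The mean of $\xi_j$ is small for almost every $A$.} Let $\mathcal B$ be any set of matrices with $\Pr[A\in\mathcal B]\ge\delta$. Primes denote quantities under the measure conditioned on $A\in\mathcal B$. This conditioning does not affect $(h,\omega_j,Z^j)$, which remains independent of $A$.

Let $\imath$ and $\imath'$ be the information densities of $(h^g;V^{j,g})$ under the original and the conditioned measure. Since $\max\{0,x\}\le\exp(x)$, we have $\xi_{j,g}\le\imath'+\exp(-\imath')+\exp(\imath-\imath')$. Each exponential has conditioned mean at most $1$. So $\Exp'\xi_{j,g}\le I'(h^g;V^{j,g})+2$.

Given $A\in\mathcal B$ and $M$, the deficiency of $A$ is at most $s+\ln(1/\delta)$ on average over $M$. Condition on $M$ and $\omega_j$, and apply \eqref{eq:subadd} to the columns of each group. Then use Lemma~\ref{lem:column} to average over $Q_j$, and Lemma~\ref{lem:bind} to average over $R_j$ and $C_j$. This gives $\Exp'\xi_j\le r_0$, where
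\[
r_0=\Order(\rho\log^2N)\left(\frac{D(s+\ln(1/\delta))}{\sigma^2}+\frac{D^2N^2}\sigma\right)+2L
\]
does not depend on $\mathcal B$. Consequently, the set of matrices $A$ with $\Exp[\xi_j\mid A]>r_0$ has probability less than $\delta$. By symmetry, this set is the same for all $j$.

\emph{Step 3: Concentration.} Fix $A$ outside this set. The triples are independent, and each satisfies $\Exp[\xi_j\mid A,\omega_j]\le2r_0$ with probability at least $1/2$. So some $j$ does, except with probability $2^{-t}\le\delta$. Fix the triples and such a $j$.

The variables $\xi_{j,1},\dots,\xi_{j,L}$ are now independent, because $\xi_{j,g}$ depends only on $h^g$ and the columns of $Z^j$ in group $g$. They lie in $[0,B]$, where $B=L\ln(1/\rho)$. As $\exp(x)\le1+2x$ on $[0,1]$, we get $\Exp\exp(\xi_j/B)\le\exp(4r_0/B)$. Hence $\xi_j\le4r_0+B\ln(1/\delta)$, except with probability $\delta$.

The total failure probability is at most $(tL+3)\delta\le N^{-2}$. \qed
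\end{proof}

We now turn to a single row of the first pair. For $\psi:\{0,1\}^N\to\mathbb C$, let $(T_\lambda\psi)(h)$ be the mean of $\psi(z)$ when the bits $z_u\sim\Ber(p(1+\lambda\chi(h_u)))$ are independent. This is a polynomial in $\lambda$, so it is defined for complex $\lambda$ too. Let $q=1/(48D)$. Norms of functions of $h$ are taken under $\Ber(\rho)^N$, and norms of functions of $z$ under $\Ber(p)^N$.

\begin{lemma}\label{lem:hyper}
If $|\lambda|\le2$ and $|\psi|\le1$, then $\|T_\lambda\psi\|_q\le1$.
\end{lemma}
\begin{proof}
Let $q_0=\ln(1/p)$, so that $2\le q_0\le q$. We prove that $\|T_\lambda\psi\|_q\le\|\psi\|_{q_0}$ for all $\psi$. For $q_0\le q$, a tensor product of contractions from $L^{q_0}$ to $L^q$ is again a contraction, by Minkowski's integral inequality (see \cite{b75}). So it suffices to treat one coordinate.

Let $\psi:\{0,1\}\to\mathbb C$ have $\|\psi\|_{q_0}=1$, and put $a=\Exp\psi$ and $b=\psi(1)-\psi(0)$. Then $|\psi|\le p^{-1/q_0}=\mathrm e$, so $|b|\le6$. Also,
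\[
|a|^2=\|\psi\|_2^2-p(1-p)|b|^2\le1-p|b|^2/2 .
\]
We have $T_\lambda\psi=a+y$, where $y=\lambda pb\chi(h)$ satisfies $\Exp y=0$, $|y|\le12D=1/(4q)$ and $\Exp|y|^2\le4pD|b|^2$. The real variable $w=|a+y|^2-|a|^2$ has $\Exp w=\Exp|y|^2$ and $|w|\le3|y|$. Using $\exp(x)\le1+x+x^2$ for $|x|\le1$, we obtain
\[
\Exp\exp(qw/2)\le1+3q^2\,\Exp|y|^2\le\exp(12q^2pD|b|^2)=\exp(qp|b|^2/4) .
\]
Finally, $|a+y|^2\le1+w-p|b|^2/2\le\exp(w-p|b|^2/2)$. Raising this to the power $q/2$ and taking means gives $\Exp|a+y|^q\le1$. \qed
\end{proof}

\begin{theorem}\label{thm:simple}
Let $1\le\alpha\le n^{1/6}/\log^2n$. In the one-way two-party model with deletions, computing an $\alpha$-estimate of $\mu$ or $\tau$ on simple bipartite graphs requires $\Omega(n^2/(\alpha^5\log^8n))$ bits.
\end{theorem}
\begin{proof}
Suppose that $s\le cn^2/(\alpha^5\log^8n)$ for a small constant $c>0$. Since $D=t^2/(\rho^2N)$ and $\sigma=\rho/(2t)$, the bound $r$ of Lemma~\ref{lem:whp} satisfies
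\[
\frac rq=\Order\left(\frac{(s+\log N)\,\alpha^5\log^8N}{N^2}+\frac{\alpha^6\log^9N}{N}+\frac{\alpha^2\log^4N}{\sqrt N}\right)=\Order(c)+o(1) .
\]
So we may assume that $r\le q$.

We switch the rows from $\nu_\Sm$ to $\nu_\La$ one at a time. Consider the step for row $v$, and condition on the types of all other rows. Let $z$ be row $v$ of $Z$, and let $V^\circ$ be the view obtained when this row of $Z$ is replaced by zeros. The true view is a function of $V^\circ$ and $z$, so the indicator that Bob accepts can be written as $\psi_{V^\circ}(z)$. The law of $(h,V^\circ)$ does not depend on $\lambda_v$, and $z$ is independent of $V^\circ$ given $h$. For $\lambda_v=\lambda$, Bob therefore accepts with probability
\[
g(\lambda)=\Exp\big[(T_\lambda\psi_{V^\circ})(h)\big] .
\]
Define the polynomial $\tilde g$ by inserting the indicator of $\imath(h;V^\circ)\le q$ into this expectation. Lemma~\ref{lem:whp}, with $\pi_v=0$ for this row, gives $|g-\tilde g|\le N^{-2}$ on $[0,1]$.

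Fix a value of $V^\circ$. Let $\varphi(h)=\Pr[h\mid V^\circ]/\Pr[h]$ if this ratio is at most $\exp(q)$, and let $\varphi(h)=0$ otherwise. Then $\|\varphi\|_1\le1$ and $\|\varphi\|_\infty\le\exp(q)$, so $\|\varphi\|_{q/(q-1)}\le\mathrm e$. By H\"older's inequality and Lemma~\ref{lem:hyper},
\[
\big|\Exp_{h\sim\Ber(\rho)^N}\big[\varphi(h)\,(T_\lambda\psi_{V^\circ})(h)\big]\big|\le\mathrm e\qquad\text{for }|\lambda|\le2 .
\]
Averaging over $V^\circ$ shows that $|\tilde g|\le\mathrm e$ on this disc. By Lemma~\ref{lem:moments}, the step changes the probability of accepting by at most $2N^{-2}+\mathrm eN^{-3}$. Summing over the $N$ steps, $\mathcal P$ has advantage $\Order(1/N)$, a contradiction. \qed
\end{proof}

\begin{corollary}
For $1\le\alpha\le n^{1/6}/\log^2n$, every one-pass algorithm that computes an $\alpha$-estimate of $\mu$ or $\tau$ uses space $\Omega(n^2/(\alpha^5\log^8n))$, even if the stream has length $\Order(n^2)$ and the graph is simple at all times.
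\end{corollary}

\section{An Insertion-deletion Streaming Algorithm}\label{sec:alg}

The parameters of the previous sections are no longer used. We first solve the following problem, where $N\le n$, $k,\beta\ge1$ and $k\beta\le10^{-5}N$.

\begin{problem}[\textsf{Gap Matching}]
A stream of updates defines a non-negative integer $N\times N$ matrix $A$. Answer \texttt{small} if $\tau(A)\le k$, and \texttt{large} if $\mu(A)\ge N/8$.
\end{problem}

\subsection{Algorithm}

Let $X$ be a set of rows and $Y$ a set of columns of a bipartite graph. The \emph{greedy matching} $M(X,Y)$ is defined recursively: an edge $(v,u)\in X\times Y$ belongs to it if and only if it contains no edge $(v',u)$ with $v'<v$ and no edge $(v,u')$ with $u'<u$. A column $u$, whether in $Y$ or not, is \emph{active for $(X,Y)$} if it has a neighbor in $X$ that is not matched to a column smaller than $u$. Active rows are defined symmetrically. A vertex of $X\cup Y$ is active if and only if it is matched.

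Let $\theta=30\ln n$ and $K=\max\{k,\theta\}$. We draw four independent vertex samples $J,S,S',T$, which contain each row and each column independently with probabilities
\[
p_J=\theta/K,\qquad p_S=1/\beta,\qquad p_{S'}=1/\beta^2,\qquad p_T=\sqrt{40/N} .
\]
For a sample $X$, let $X_r$ and $X_c$ be its rows and its columns, and let $a_X=\lceil16(Kp_X+\theta)\rceil$.

\vspace{0.1cm}
\noindent\textbf{While processing the stream:} For every ordered pair of samples $(X,Y)\ne(S,S)$, run $\lceil5\log_2n\rceil$ independent repetitions of the following. Hash the rows uniformly into $8a_X$ buckets and the columns into $8a_Y$ buckets. For each pair of buckets, maintain the sum of the entries of $A_{X_r\times Y_c}$ that fall into it.

\vspace{0.1cm}
\noindent\textbf{Post-processing:} A position in $X_r\times Y_c$ is \emph{reported} if its counter is positive in all repetitions. Every edge is reported. Carry out the following steps, treating the reported positions as the edges.
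\begin{enumerate}
\item Obtain $J^*$ from $J$ by removing all vertices with more than $2\theta$ neighbors in $J$.
\item Call a vertex \emph{big} if it has more than $2\theta$ neighbors in $J^*$. Remove the big vertices from $S$ and $S'$.
\item \emph{Discard} every vertex of $T$ that is big, active for $(S'_r,S_c)$, or active for $(S_r,S'_c)$.
\item Answer \texttt{large} if more than $p_TN/1000$ rows or more than $p_TN/1000$ columns were discarded, or if two remaining vertices of $T$ are adjacent. Otherwise answer \texttt{small}.
\end{enumerate}

Since $a_J=\Order(\theta)$, the space used is
\begin{equation}\label{eq:space}
\OrderT\left(\Big(1+\frac k\beta+\frac k{\sqrt N}\Big)\Big(1+\frac k{\beta^2}+\frac k{\sqrt N}\Big)\right) .
\end{equation}

\subsection{Analysis}

\begin{lemma}\label{lem:large}
If $\mu(A)\ge N/8$, then the answer is \texttt{large} with probability at least $0.9$.
\end{lemma}
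\begin{proof}
Fix a matching of size at least $N/8$. Except with probability $\exp(-p_T^2N/8)<0.01$, one of its edges has both endpoints in $T$. This edge is reported, so the answer \texttt{small} requires that one of its endpoints is discarded.

The set of discarded rows is computed without using $T_c$, so it is independent of $T_c$. Hence the probability that it has size at most $p_TN/1000$ and contains a row whose partner lies in $T_c$ is at most $p_T^2N/1000=0.04$. The same holds for columns. \qed
\end{proof}

For the other case we need two properties of greedy matchings.

\begin{lemma}\label{lem:greedy}
Consider a bipartite graph with a vertex cover of size at most $k$. Let $X$ contain each row with probability $1/\beta^2$ and $Y$ each column with probability $1/\beta$, all independently. Then the expected number of vertices that are active for $(X,Y)$ is at most $2k\beta$. For every row $v$, the expected number of edges at $v$ with no active endpoint is at most $\beta$.
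\end{lemma}
\begin{proof}
Every edge of $M=M(X,Y)$ contains a sampled vertex of the cover, so $\Exp|M|\le k/\beta$. Whether column $u$ is active is determined by $X$ and $Y\cap[u-1]$, so it is independent of whether $u\in Y$. The active columns in $Y$ are exactly the matched ones. Hence the expected number of active columns is $\beta\,\Exp|M|\le k$. In the same way, the expected number of active rows is $\beta^2\,\Exp|M|\le k\beta$.

If $v$ is not active, then all its neighbors in $Y$ are matched, so none of its inactive neighbors lies in $Y$. Fix $X$ and reveal $Y$ column by column. Each inactive neighbor of $v$ is known to be inactive before its membership is revealed, and it then joins $Y$ with probability $1/\beta$. The expected number of inactive neighbors seen before one of them joins $Y$ is thus at most $\beta$. \qed
\end{proof}

\begin{lemma}\label{lem:small}
If $\tau(A)\le k$, then the answer is \texttt{small} with probability at least $0.9$.
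\end{lemma}
\begin{proof}
Fix a vertex cover $\Gamma$ with $|\Gamma|\le k$. Call a vertex \emph{sparse} if it has at most $8K$ distinct neighbors. All vertices outside $\Gamma$ are sparse. By Chernoff bounds, the following hold with probability $1-o(1)$:
\begin{itemize}
\item each sample $X$ contains at most $a_X$ vertices of $\Gamma$, and at most $a_X$ neighbors of each sparse vertex;
\item $J$ contains at most $2\theta$ vertices of $\Gamma$, and more than $4\theta$ neighbors of each vertex that is not sparse.
\end{itemize}

Assume this, and let $(v,u)\in X_r\times Y_c$ be a non-edge between sparse vertices. Its counter is zero if the bucket of $v$ contains no other row of $X_r$ that lies in $\Gamma$ or is adjacent to $u$, and the symmetric condition holds for the bucket of $u$. Indeed, an edge counted there has an endpoint in $\Gamma$, which must be $v$ or $u$, and then its other endpoint is excluded. At most $2a_X$ rows and $2a_Y$ columns must be avoided, so the counter is zero with probability at least $1/2$ in each repetition. With probability $1-o(1)$, therefore, no non-edge between sparse vertices is reported. Let $\mathcal E$ be the event that all of the above holds.

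On $\mathcal E$, Step~1 removes from $J$ all vertices that are not sparse, and it removes no vertex outside $\Gamma$. So $J^*$ consists of sparse vertices and $|J\setminus J^*|\le2\theta$. Let $B$ be the set of all vertices with more than $2\theta$ true neighbors in $J^*$. On $\mathcal E$, we have $B\subseteq\Gamma$, and every vertex that is not sparse lies in $B$. Step~2 then finds exactly the sampled vertices of $B$: for a sparse vertex the count is correct, and for any other vertex it can only be too large. Consequently, on $\mathcal E$, Steps~3 and~4 are carried out on the true graph $A-B$.

It remains to analyze these steps on the true graph. The set $B$ depends only on $A$, $J$, and the hash functions for the pair $(J,J)$, so it is independent of $S$, $S'$ and $T$. Fix $B\subseteq\Gamma$. Apply Lemma~\ref{lem:greedy} in $A-B$ to $(S'_r,S_c)$ and, with rows and columns exchanged, to $(S_r,S'_c)$. In expectation, at most $k+4k\beta\le5k\beta$ vertices are big or active. Every edge between two of the other vertices has an endpoint in $\Gamma$, so there are at most $k\beta$ such edges in expectation.

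The sample $T$ is independent of all this. By Markov's inequality, Step~4 answers \texttt{large} with probability at most
\[
\frac{5k\beta\,p_T}{p_TN/1000}+p_T^2\,k\beta\le0.05+0.0004 .
\]
Adding the probability that $\mathcal E$ fails proves the lemma. \qed
\end{proof}

\begin{theorem}\label{thm:alg}
For $1\le\alpha\le\sqrt n$, there is a one-pass insertion-deletion streaming algorithm that computes an $\alpha$-estimate of $\mu$ or $\tau$ on general multi-graphs with space $\OrderT(n^2/\alpha^5+n^{3/2}/\alpha^3)$.
\end{theorem}
\begin{proof}
If $\alpha<10^6$, store the whole input graph $G$. Otherwise, for every power of two $N\le n$, we run a test that answers \texttt{large} if $\mu(G)\ge N$ and \texttt{small} if $\mu(G)\le2N/\alpha$.

For $N<\alpha/2$, the test checks with one counter whether $G$ has an edge. For $N\ge\alpha/2$, choose independent uniform maps $f,f'$ from the vertices of $G$ to $[N]$. Apply each update of an edge $\{x,y\}$ to the entries $(f(x),f'(y))$ and $(f(y),f'(x))$ of a matrix $A$, and solve \textsf{Gap Matching} on $A$ with $k=8N/\alpha$ and $\beta=10^{-5}\alpha/8$.

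If $\mu(G)\le2N/\alpha$, then $\tau(A)\le2\tau(G)\le4\mu(G)\le k$. If $\mu(G)\ge N$, then $N$ disjoint edges of $G$ give $N$ independent uniform positions at which $A$ is non-zero. In expectation, at least $N/\mathrm e^2>0.135N$ of them share neither their row nor their column with another one. Moving one position changes this number by at most $3$, so by McDiarmid's inequality $\mu(A)\ge N/8$ with probability at least $0.99$. By Lemmas~\ref{lem:large} and~\ref{lem:small}, each test is correct with probability at least $0.89$. Taking majorities of $\Order(\log n)$ independent copies, all tests are correct with high probability.

Let $N^*$ be the largest $N$ with answer \texttt{large}, and output $2N^*/\alpha$. If there is none, output $0$. Since $2N^*/\alpha<\mu(G)<2N^*$, the output is an $\alpha$-estimate. In \eqref{eq:space}, the first factor is $\Order(n/\alpha^2)$ and the second is $\Order(n/\alpha^3+\sqrt n/\alpha)$, which gives the space bound. For $\tau$, compute an $(\alpha/2)$-estimate of $\mu$ and multiply it by $\alpha$. \qed
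\end{proof}

Theorems~\ref{thm:multi} and~\ref{thm:alg} together give our main result.

\begin{corollary}
For every $1\le\alpha\le\sqrt n$, the one-pass space complexity of computing an $\alpha$-estimate of $\mu$ or $\tau$ in insertion-deletion streams of polynomial length is $\tilde\Theta(n^2/\alpha^5+n^{3/2}/\alpha^3)$.
\end{corollary}

\end{document}
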